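\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The maximal order of Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed non-zero integers $m$ and $n$, we prove that the maximum of
$|S(m,n;c)|/\sqrt c$ over $c\le x$ is
$\exp((\log 2+o(1))\log x/\log\log x)$. This matches the maximal order of the
divisor function in the Weil--Estermann bound. The largest values known before,
from the work of Jiang and Lau, were fixed powers of $\log c$. We also determine
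the frequency of large values on the logarithmic scale, and we extend both
results to hyper-Kloosterman sums with squarefree moduli.
\end{abstract}

\maketitle

\section{Introduction}

The size of Kloosterman sums governs many estimates in analytic number theory,
from the circle method to the Fourier coefficients of automorphic forms. They
usually occur with fixed arguments and a varying modulus, and this is the aspect
in which they are least understood.

Let $m,n$ be fixed non-zero integers, put $e(t)=e^{2\pi it}$, and write
\[
 S(m,n;c)=\sum_{\substack{v\bmod c\\ (v,c)=1}}
 e\Bigl(\frac{mv+n\bar v}{c}\Bigr).
\]
The bound of Weil \cite{Weil} and Estermann \cite{Est} (see also
\cite[Corollary 11.12]{IK}) states that
\begin{equation}\label{eq:weil}
 |S(m,n;c)|\le (m,n,c)^{1/2}\,\tau(c)\sqrt c,
\end{equation}
where $\tau$ is the divisor function. By a theorem of Wigert \cite{Wig},
\[
 \max_{c\le x}\tau(c)=\exp\Bigl((\log2+o(1))\frac{\log x}{\log\log x}\Bigr).
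\]
It is natural to ask how much of the factor $\tau(c)$ is really needed. If $m$
may depend on $c$, then Katz's vertical Sato--Tate law \cite{Katz} and the
Chinese remainder theorem allow one to make the local factors of $S(m,n;c)$
large simultaneously. For fixed $m$ and $n$ there is no such freedom, since the
factor at each prime divisor of $c$ is determined by the rest of $c$.

Michel \cite{Mic} showed that $|S(1,1;c)|\gg\sqrt c$ for infinitely many
products $c$ of two primes. The average of $|S(1,1;c)|$ was studied by Hooley
\cite{Hoo} and then by Fouvry and Michel \cite{FM}, whose upper and lower bounds
differ by a power of the logarithm. Recently Jiang and Lau \cite{JL} found the
order of magnitude of the absolute moments over the modulus; see also the work of
Xi \cite{Xi} on these moments. Jiang and Lau deduced that, for fixed $B>0$, the
normalized sums exceed $(\log x)^B$ for a proportion $(\log x)^{-I(B)+o(1)}$ of
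the moduli up to $x$, with an explicit function $I$. They also obtained
\begin{equation}\label{eq:JL}
 S(m,n;c)=\Omega\bigl(\sqrt c\,(\log c)^B\bigr)
 \qquad\text{for every fixed }B>0.
\end{equation}
To our knowledge, \eqref{eq:JL} is the strongest lower bound in the literature.
Our main result determines the maximal order.

\begin{thm}\label{thm:max}
Let $m,n$ be fixed non-zero integers. As $x\to\infty$, we have
\[
 \max_{c\le x}\frac{|S(m,n;c)|}{\sqrt c}
 =\exp\Bigl((\log2+o(1))\frac{\log x}{\log\log x}\Bigr).
\]
\end{thm}

We obtain this by counting the large values, in a range that starts at a large
power of $\log x$ and reaches almost to the maximum.

\begin{thm}\label{thm:tail}
Let $m,n$ be fixed non-zero integers and let $0<\varepsilon<1$. There is a
constant $C_0$ such that, for all large $x$ and all real $k$ with
\begin{equation}\label{eq:range}
 C_0\log\log x\le k\le(1-\varepsilon)\frac{\log x}{\log\log x},
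\end{equation}
we have
\[
 x\Bigl(\frac{\log\log x}{k}\Bigr)^{(1+\varepsilon)k}
 \le\#\Bigl\{c\le x:\frac{|S(m,n;c)|}{\sqrt c}\ge2^k\Bigr\}
 \le x\Bigl(\frac{\log\log x}{k}\Bigr)^{(1-\varepsilon)k}.
\]
\end{thm}

\begin{cor}\label{cor:beta}
For fixed $0<\beta<1$, we have
\[
 \#\Bigl\{c\le x:\frac{|S(m,n;c)|}{\sqrt c}\ge2^{\beta\log x/\log\log x}\Bigr\}
 =x^{1-\beta+o(1)}.
\]
\end{cor}

Let us describe the ideas behind the lower bound. We take $c=ar$, where $a$ is a
product of many small primes and $r$ varies. The Kloosterman sum splits into a
sum modulo $a$ and a sum modulo $r$. We cannot evaluate the moments of the second
factor. We therefore use a mixed moment, in which the first factor is raised to a
high power and the second is only required to stay away from zero. To reach the
constant $\log2$, the variable $r$ must be smaller than any fixed power of $a$.
It then runs through a very short interval modulo $a$, and we treat this interval
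by the $q$-analogue of van der Corput's method.

Several ingredients come from earlier work. Large values are detected by
multiplicative weights in Soundararajan's resonance method \cite{Sou}, and a
mixed moment whose high power falls only on a tractable factor is used by Gou
\cite{Gou} for sums of two prime squares. Excluding small local factors one prime
at a time is an idea of Michel \cite{Mic} and Fouvry--Michel \cite{FM}. The
$q$-van der Corput method is due to Heath-Brown \cite{HB} and Graham--Ringrose
\cite{GR}; for general trace functions see Wu and Xi \cite{WX}.

The method applies in every dimension. For $N\ge2$, let
\[
 \Kl_N(h;c)=c^{-(N-1)/2}
 \sum_{\substack{v_1,\dots,v_{N-1}\bmod c\\ (v_1\cdots v_{N-1},c)=1}}
 e\Bigl(\frac{v_1+\dots+v_{N-1}+h\,\overline{v_1\cdots v_{N-1}}}{c}\Bigr)
\]
be the normalized hyper-Kloosterman sum. For squarefree $c$, Deligne's bound
gives
\begin{equation}\label{eq:deligne}
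 |\Kl_N(h;c)|\le N^{\omega(c)},
\end{equation}
where $\omega(c)$ is the number of prime divisors of $c$.

\begin{thm}\label{thm:hyper}
Let $N\ge2$ and $h\ne0$ be fixed integers. Theorems \ref{thm:max} and
\ref{thm:tail} and Corollary \ref{cor:beta} remain true when $c$ is restricted to
squarefree integers, $S(m,n;c)/\sqrt c$ is replaced by $\Kl_N(h;c)$, and $2$ is
replaced by $N$.
\end{thm}

All of these results are unconditional. They concern absolute values, and we do
not determine the signs of the extreme values.

In Section \ref{sec:strategy} we reduce the theorems to two counting estimates
and state the mixed moment bound. Section \ref{sec:complete} contains the input
from algebraic geometry, and Section \ref{sec:vdc} the estimate for short sums.
The mixed moment bound is proved in Section \ref{sec:aux}. The two counting
estimates are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

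\section{Proof Strategy and Initial Reductions}\label{sec:strategy}

From now on $N\ge2$ and $h\ne0$ are fixed, and all constants may depend on them.
For the classical sums we take $N=2$ and $h=mn$, so that
$S(m,n;c)=\sqrt c\,\Kl_2(h;c)$ whenever $(c,h)=1$. We write $L=\log\log x$. The
least prime factor of $r$ is $P^-(r)$, with $P^-(1)=\infty$, and $\tau_N$ is the
$N$-fold divisor function. The symbol $\E$ denotes an average over a finite set.

Put
\[
 K(u;c)=\Kl_N(h\bar u^N;c)\quad\text{if }(u,c)=1,
 \qquad K(u;c)=0\quad\text{otherwise}.
\]
The Chinese remainder theorem gives the twisted multiplicativity
\begin{equation}\label{eq:twist}
 K(u;c_1c_2)=K(uc_2;c_1)K(uc_1;c_2)\qquad\text{for }(c_1,c_2)=1.
\end{equation}
In particular, for squarefree $c$,
\begin{equation}\label{eq:product}
 K(u;c)=\prod_{p\mid c}K(uc/p;p).
\end{equation}
Define
\begin{align*}
 \mathcal N(x,k)&=\#\{c\le x:\ c\text{ squarefree},\ (c,h)=1,\ |K(1;c)|\ge N^k\},\\
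 \mathcal D(x,k)&=\#\{c\le x:\ |h|^{1/2}\tau_N(c)\ge N^k\}.
\end{align*}
By \eqref{eq:weil} and \eqref{eq:deligne}, the counting functions in Theorems
\ref{thm:tail} and \ref{thm:hyper} lie between $\mathcal N(x,k)$ and
$\mathcal D(x,k)$. We shall prove, for large $x$, that
\begin{align}
 \mathcal D(x,k)&\le x\,(C_1L/k)^k &&\text{for all }k\ge L,\label{eq:upper}\\
 \mathcal N(x,k)&\ge x\,(L/k)^{(1+\varepsilon)k}
 &&\text{in the range \eqref{eq:range}},\label{eq:lower}
\end{align}
where $C_1=e^2N|h|^{1/2}$ and $C_0$ is large in terms of $\varepsilon$.

\begin{proof}[Proof of the main results assuming \eqref{eq:upper} and
\eqref{eq:lower}]
If $C_0^\varepsilon\ge C_1$, then $C_1L/k\le(L/k)^{1-\varepsilon}$ in the range
\eqref{eq:range}, and Theorem \ref{thm:tail} follows. For $k=\beta\log x/L$ with
$\beta>0$ fixed, we have $(L/k)^k=x^{-\beta+o(1)}$ and $C_1^k=x^{o(1)}$. Since
$\varepsilon$ is arbitrary, this gives Corollary \ref{cor:beta}. It also shows,
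for large $x$, that $\mathcal N(x,k)>0$ if $\beta<1$ and $\mathcal D(x,k)=0$ if
$\beta>1$. This is Theorem \ref{thm:max}. The same deductions for general $N$
give Theorem \ref{thm:hyper}.
\end{proof}

\subsection{The Lower Bound}
Fix an integer $j\ge1$ and a real number $0<\xi<1$. In this subsection and in
Sections \ref{sec:complete}--\ref{sec:aux}, constants and the meaning of ``large
$x$'' may also depend on $j$ and $\xi$.

Let $G=\mathrm{SU}(N)$ if $N$ is odd and $G=\mathrm{USp}(N)$ if $N$ is even, with
its Haar probability measure. Put
\[
 I_j=\int_G|\tr g|^{2j}\,dg,\qquad M(p)=\E_{u\bmod p}|K(u;p)|^{2j}.
\]
The number $I_j$ is a positive integer. Since the maximum of $|\tr g|$ is $N$,
\begin{equation}\label{eq:Ij}
 \lim_{j\to\infty}I_j^{1/(2j)}=N.
\end{equation}
Lemma \ref{lem:corr} below shows that $M(p)\to I_j$ as $p\to\infty$. We may
therefore fix $p_0\ge2N|h|$ such that $M(p)\ge I_j/2$ for all $p>p_0$.

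Let $y=\exp(\sqrt{\log x})$. We call a positive integer $a$ \emph{admissible} if
it is squarefree, $a\le x^{1-\xi}$, and all its prime factors lie in $(p_0,y]$.
For such $a$, put
\[
 M(a)=\prod_{p\mid a}M(p),\qquad w_a(r)=\frac{|K(r;a)|^{2j}}{M(a)}.
\]
The weight $w_a$ has period $a$ and mean $1$. It vanishes unless $(r,a)=1$, and
\begin{equation}\label{eq:wmax}
 0\le w_a(r)\le(2N^{2j})^{\omega(a)}.
\end{equation}
By \eqref{eq:twist}, we have $K(1;ar)=K(r;a)K(a;r)$ when $(a,r)=1$. The following
mixed moment estimate shows that the second factor cannot destroy all the large
values of the first.

\begin{prop}\label{prop:mixed}
There is a constant $\eta>0$ such that, for large $x$ and uniformly for
admissible $a$,
\[
 \sum_{\substack{r\le x/a,\ r\ \mathrm{squarefree}\\
 P^-(r)>y,\ |K(a;r)|\ge\eta}}w_a(r)\gg\frac{x}{a\log x}.
\]
\end{prop}

It is essential that $a$ may be as large as $x^{1-\xi}$. We obtain
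\eqref{eq:lower} by applying the proposition to integers $a$ with slightly more
than $k$ prime factors.

\subsection{The Upper Bound}
The estimate \eqref{eq:upper} involves only the divisor function. It follows in a
standard way from a moment of $\tau_N$ whose order grows with $k/L$. We include
the short argument in order to have the required uniformity.

\section{Some Lemmas on Complete Sums}\label{sec:complete}

We use the following facts from \cite[Theorems 4.1.1 and 11.1, Corollary
11.3]{Katz}. As usual, the coefficient field of a sheaf is identified with
$\mathbb C$.

\begin{thm}[Deligne, Katz]\label{thm:katz}
Let $p$ be an odd prime. There is a lisse sheaf $\mathcal K$ of rank $N$ on
$\mathbb G_m/\F_p$, pure of weight $0$, whose trace at $v\in\F_p^\times$ is
$(-1)^{N-1}\Kl_N(v;p)$. It is tame at $0$, and all its breaks at $\infty$ equal
$1/N$. Its arithmetic and geometric monodromy groups both equal $\mathbf G$,
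where $\mathbf G=\mathrm{SL}_N$ for odd $N$ and $\mathbf G=\mathrm{Sp}_N$ for
even $N$.
\end{thm}

For $u\in\F_p$, put
\[
 f_p(u)=|K(u;p)|^{2j}-M(p).
\]
This function is real, has mean zero, and satisfies $|f_p|\le N^{2j}$. The next
lemma is close to the estimates of Fouvry, Kowalski and Michel \cite{FKM} for
Gowers norms of trace functions.

\begin{lem}[Shifted correlations]\label{lem:corr}
Let $p>2N|h|$. Then $M(p)=I_j+O(p^{-1/2})$. Moreover, for $J\ge0$ and any
non-zero $b_1,\dots,b_J\in\F_p$, not necessarily distinct,
\[
 \E_{u\bmod p}f_p(u)f_p(u+b_1)\cdots f_p(u+b_J)\ll_Jp^{-1/2}.
\]
\end{lem}

\begin{proof}
Put $\tilde f_p(u)=|K(u;p)|^{2j}-I_j$. It suffices to prove the displayed bound
for $\tilde f_p$. Indeed, the case $J=0$ then gives the estimate for $M(p)$, and
hence $f_p=\tilde f_p+O(p^{-1/2})$ pointwise.

Let $\mathcal F$ be the pull-back of $\mathcal K$ under the finite \'etale map
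$u\mapsto hu^{-N}$ of $\mathbb G_m$. Since $\mathbf G$ is connected, both
monodromy groups of $\mathcal F$ are still $\mathbf G$. Since $p\nmid N$, the
sheaf $\mathcal F$ is tame at $\infty$ and all its breaks at $0$ equal $1$.

The sheaf $(\mathcal F\otimes\mathcal F^\vee)^{\otimes j}$ has trace
$|K(u;p)|^{2j}$ at $u\in\F_p^\times$. Decompose it into irreducible
representations of $\mathbf G$. The trivial representation occurs $I_j$ times.
Let $\mathcal G$ be the sum of the other constituents, so that $\mathcal G$ has
trace function $\tilde f_p$ on $\F_p^\times$.

Each constituent $\mathcal E$ of $\mathcal G$ is geometrically irreducible, and
we claim that it is ramified at $0$. The wild inertia group at $0$ acts on
$\mathcal F$ through a non-trivial finite $p$-subgroup of $\mathbf G$. The kernel
of a non-trivial irreducible representation of $\mathbf G$ lies in the centre,
whose order divides $N$ and is therefore prime to $p$. Thus wild inertia acts
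non-trivially on $\mathcal E$, as claimed.

Let $\mathcal H$ be the tensor product of the pull-backs of $\mathcal G$ under
the maps $u\mapsto u+b_i$; for $J=0$ it is the constant sheaf. As no $b_i$ is
zero, $\mathcal H$ is unramified at $0$. Put
$U=\mathbb A^1\setminus\{0,-b_1,\dots,-b_J\}$. A non-zero geometric homomorphism
$\mathcal E\to\mathcal H^\vee$ on $U$ would be injective, and would force
$\mathcal E$ to be unramified at $0$. So there is no such homomorphism, and
\[
 H^2_c(U_{\overline\F_p},\mathcal G\otimes\mathcal H)=0.
\]
The group $H^0_c$ also vanishes, because $U$ is an affine curve. The sheaf
$\mathcal G\otimes\mathcal H$ has rank $O_J(1)$, there are at most $J+2$ points
of $\mathbb P^1$ outside $U$, and all breaks at these points are at most $1$. The
Grothendieck--Ogg--Shafarevich formula therefore gives $\dim H^1_c=O_J(1)$. By
Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{Del}, the eigenvalues of Frobenius on
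$H^1_c$ have modulus at most $\sqrt p$. The trace formula now gives
\[
 \sum_{u\in U(\F_p)}\tilde f_p(u)\tilde f_p(u+b_1)\cdots\tilde f_p(u+b_J)
 \ll_J\sqrt p.
\]
The remaining values of $u$ contribute $O_J(1)$.
\end{proof}

\begin{lem}[Small values are rare]\label{lem:small}
For every $\gamma>0$ there is $\eta_0\in(0,1)$ such that, for all sufficiently
large primes $p$,
\[
 \#\{u\bmod p:\ |K(u;p)|<\eta_0\}\le\gamma p.
\]
\end{lem}

\begin{proof}
The first assertion of Lemma \ref{lem:corr} holds for every $j$. Since
$|K(u;p)|^2\in[0,N^2]$, its distribution converges weakly to that of $|\tr g|^2$.
Hence
\[
 \limsup_{p\to\infty}\frac1p\#\{u\bmod p:\ |K(u;p)|\le\eta_0\}
 \le\operatorname{meas}\{g\in G:\ |\tr g|\le\eta_0\}.
\]
The function $|\tr g|^2$ is real-analytic and not identically zero on the
connected group $G$, so its zero set has measure zero. The right-hand side
therefore tends to $0$ with $\eta_0$.
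\end{proof}

\section{Friable Moduli and a $q$-van der Corput Estimate}\label{sec:vdc}

For a real function $F$ on $\Z/q\Z$ and an integer $s\ge0$, define
\[
 \Delta_s(F)=\E_{\mathbf b\in(\Z/q\Z)^s}\Bigl|\E_{u\bmod q}
 \prod_{\boldsymbol\sigma\in\{0,1\}^s}
 F(u+\boldsymbol\sigma\cdot\mathbf b)\Bigr|.
\]
This quantity is unchanged by an invertible affine change of variable. By the
Chinese remainder theorem, it is multiplicative on products of functions to
coprime moduli. For $s\ge1$ it satisfies
\begin{equation}\label{eq:recursion}
 \Delta_s(F)=\E_{b\bmod q}\Delta_{s-1}\bigl(F(\cdot)F(\cdot+b)\bigr).
\end{equation}
For all but a proportion $O_s(1/p)$ of the vectors $\mathbf b\in\F_p^s$, we have
$\boldsymbol\sigma\cdot\mathbf b\ne0$ for every $\boldsymbol\sigma\ne\mathbf0$.
Lemma \ref{lem:corr} with $J=2^s-1$ thus gives
\begin{equation}\label{eq:gowers}
 \Delta_s(f_p)\ll_sp^{-1/2}\qquad(p>2N|h|).
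\end{equation}

We need the following form of the method of \cite{HB,GR}.

\begin{lem}[$q$-van der Corput inequality]\label{lem:vdc}
Let $s\ge0$, let $q_0,\dots,q_s\le Q$ be pairwise coprime positive integers, and
let $F_i:\Z/q_i\Z\to[-1,1]$. If $\mathcal I$ is a set of $Y\ge Q^2$ consecutive
integers, then
\[
 \Bigl|\E_{t\in\mathcal I}F_0(t)F_1(t)\cdots F_s(t)\Bigr|^{2^s}
 \ll_s\Delta_s(F_0)+\frac{Q^2}{Y}.
\]
\end{lem}

\begin{proof}
We use induction on $s$. For $s=0$, split $\mathcal I$ into complete periods and
fewer than $q_0$ further integers.

Let $s\ge1$. Denote the average by $\Sigma$ and put $F=F_0\cdots F_{s-1}$.
Replacing $t$ by $t+bq_s$, with $0\le b<q_0$, leaves $F_s$ unchanged and changes
$\Sigma$ by $O(Q^2/Y)$. Hence
\[
 \Sigma=\E_{t\in\mathcal I}F_s(t)\E_{0\le b<q_0}F(t+bq_s)+O(Q^2/Y).
\]
By the Cauchy--Schwarz inequality and then Jensen's inequality,
\[
 |\Sigma|^{2^s}\ll_s\E_{0\le b,b'<q_0}
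 \Bigl|\E_{t\in\mathcal I}F(t+bq_s)F(t+b'q_s)\Bigr|^{2^{s-1}}+\frac{Q^2}{Y}.
\]
Apply the induction hypothesis to the functions $F_i(t+bq_s)F_i(t+b'q_s)$ with
$i<s$. This gives
\[
 |\Sigma|^{2^s}\ll_s\E_{0\le b,b'<q_0}
 \Delta_{s-1}\bigl(F_0(\cdot)F_0(\cdot+(b'-b)q_s)\bigr)+\frac{Q^2}{Y}.
\]
Since $(b'-b)q_s$ is uniformly distributed modulo $q_0$, the last average equals
$\Delta_s(F_0)$ by \eqref{eq:recursion}.
\end{proof}

\begin{lem}[The weight on short progressions]\label{lem:short}
Fix $0<\theta<1$. There is $\kappa\in(0,\theta)$ such that, for large $x$,
\[
 \E_{t\in\mathcal I}w_a(\alpha t+b)=1+O_\theta(x^{-\kappa}).
\]
This holds uniformly for admissible $a$, integers $\alpha,b$ with $(\alpha,a)=1$,
and sets $\mathcal I$ of at least $x^\theta$ consecutive integers.
\end{lem}

\begin{proof}
For $p\mid a$ and $d\mid a$, put
\[
 g_p(t)=N^{-2j}f_p\bigl((\alpha t+b)a/p\bigr),\qquad g_d=\prod_{p\mid d}g_p.
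\]
Then $g_d$ has period $d$ and $|g_d|\le1$. As $p\nmid\alpha a/p$, each $g_p$ has
mean zero and satisfies the bound \eqref{eq:gowers}. By \eqref{eq:product},
\begin{equation}\label{eq:expand}
 w_a(\alpha t+b)=\sum_{d\mid a}\frac{N^{2j\omega(d)}}{M(d)}\,g_d(t).
\end{equation}
The term $d=1$ equals $1$. Since $\omega(a)\ll\log x/L$, the sum of the
coefficients in \eqref{eq:expand} is at most
$(1+2N^{2j})^{\omega(a)}=x^{o(1)}$.

Let $Q=x^{\theta/4}$ and $s=\lceil8/\theta\rceil$. If $1<d\le Q$, then $g_d$ has
mean zero, and so its average over $\mathcal I$ is $O(x^{-3\theta/4})$.

Suppose that $d>Q$. Collect the prime factors of $d$ into groups, closing a group
as soon as its product exceeds $Q^{1/2}$. Each product is at most
$Q^{1/2}y\le Q$. Since $Q<d\le x$, at least one and at most $8/\theta$ groups are
closed, and at most one further group is left over. Adding factors equal to $1$
if necessary, we obtain
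\[
 d=q_0q_1\cdots q_s,\qquad q_i\le Q,\qquad q_0>x^{\theta/8},
\]
with the $q_i$ pairwise coprime. By \eqref{eq:gowers} and multiplicativity, there
is a constant $C_s$ such that
\[
 \Delta_s(g_{q_0})\le C_s^{\omega(q_0)}q_0^{-1/2}
 \ll_\theta q_0^{-2/5}\le x^{-\theta/20}.
\]
Lemma \ref{lem:vdc}, with $F_i=g_{q_i}$, now shows that the average of $g_d$ over
$\mathcal I$ is $O_\theta(x^{-2\kappa})$, where $\kappa=\theta/(40\cdot2^s)$.
Inserting these bounds into \eqref{eq:expand} completes the proof.
\end{proof}

\section{Sieve Estimates for the Lower Bound}\label{sec:aux}

Throughout this section $\theta=\xi/15$. We use the fundamental lemma of the
sieve in the following form \cite[Fundamental Lemma 6.3]{IK}. Let $D\ge z\ge2$,
and let $P$ be a product of distinct primes not exceeding $z$. There are weights
$\lambda_d^\pm$, supported on $d\le D$ and bounded by $1$ in absolute value, such
that
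\[
 \sum_{d\mid(v,P)}\lambda_d^-\le\mathbf 1_{(v,P)=1}\le\sum_{d\mid(v,P)}\lambda_d^+
\]
for all $v$, and
\begin{equation}\label{eq:fund}
 \sum_{d\mid P}\frac{\lambda_d^\pm}{d}
 =\bigl(1+O(e^{-\log D/\log z})\bigr)\prod_{p\mid P}\Bigl(1-\frac1p\Bigr),
\end{equation}
with an absolute implied constant.

We take $D=x^\theta$ and $z=x^\delta$, where $\delta\in(0,\theta)$ is fixed and
so small that the $O$-term in \eqref{eq:fund} is at most $1/4$ in absolute value.
Note that $z>y$ for large $x$. For admissible $a$, put
\[
 \Pi_a=\prod_{p\le z,\ p\nmid a}\Bigl(1-\frac1p\Bigr)\gg\frac1{\log x}.
\]

\begin{lem}[Weighted sieve bound]\label{lem:sieve}
Let $x$ be large, let $a$ be admissible, and let $(\alpha,a)=1$. Let $\ell$ be
either $1$ or a prime exceeding $z$. For every integer $b$ and every
$Y\ge\ell x^{3\theta}$,
\[
 \frac{Y\Pi_a}{2\ell}
 \le\sum_{\substack{v\le Y,\ v\equiv b\ (\mathrm{mod}\ \ell)\\ P^-(v)>z}}
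 w_a(\alpha v)\le\frac{2Y\Pi_a}{\ell}.
\]
\end{lem}

\begin{proof}
Let $P$ be the product of the primes $p\le z$ not dividing $a$. Since
$w_a(\alpha v)=0$ unless $(v,a)=1$, we may replace the condition $P^-(v)>z$ by
$(v,P)=1$.

Let $d\mid P$ with $d\le x^\theta$. The positive integers $v\le Y$ with $d\mid v$
and $v\equiv b\pmod\ell$ form a progression with difference $d\ell$ and with
$Y/(d\ell)+O(1)$ terms. Here $Y/(d\ell)\ge x^{2\theta}$ and $(\alpha d\ell,a)=1$.
Lemma \ref{lem:short} therefore gives
\[
 \sum_{\substack{v\le Y,\ v\equiv b\ (\mathrm{mod}\ \ell)\\ d\mid v}}
 w_a(\alpha v)=\frac{Y}{d\ell}\bigl(1+O(x^{-\kappa})\bigr).
\]
Multiply by $\lambda_d^\pm$ and sum over $d$. By \eqref{eq:fund}, both main terms
lie between $3Y\Pi_a/(4\ell)$ and $5Y\Pi_a/(4\ell)$. The error terms add up to
$O(Y\ell^{-1}x^{-\kappa}\log x)=o(Y\Pi_a/\ell)$. As $w_a\ge0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mixed}]
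Put $R=x/a$, so that $R^{1/5}\ge x^{\xi/5}=x^{3\theta}$. Let
\[
 \mathcal R=\{r\le R:\ \text{all prime factors of $r$ lie in }(z,R^{2/5}]\}.
\]
Each $r\in\mathcal R$ has at most $1/\delta$ prime factors.

We first bound the total weight of $\mathcal R$ from below. Let $p_1,p_2$ be
primes in $(R^{3/10},R^{1/3}]$. Then $R^{1/3}\le R/(p_1p_2)<R^{2/5}$. Hence
$p_1p_2v\in\mathcal R$ whenever $v\le R/(p_1p_2)$ and $P^-(v)>z$. A given
$r\in\mathcal R$ arises from at most $\delta^{-2}$ triples $(p_1,p_2,v)$. By
Lemma \ref{lem:sieve} with $\alpha=p_1p_2$ and $\ell=1$,
\begin{equation}\label{eq:total}
 \sum_{r\in\mathcal R}w_a(r)
 \ge\frac{\delta^2R\,\Pi_a}{2}
 \Bigl(\sum_{R^{3/10}<p\le R^{1/3}}\frac1p\Bigr)^2
 \ge\frac{\delta^2}{200}R\,\Pi_a
\end{equation}
for large $x$, because the sum over $p$ tends to $\log(10/9)>1/10$.

Let $\eta_0$ be given by Lemma \ref{lem:small} with $\gamma=\delta^3/800$. Call
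$r\in\mathcal R$ \emph{bad} if $|K(ar/\ell;\ell)|<\eta_0$ for some prime
$\ell\mid r$. For such a prime, write $r=\ell v$. Since $\ell\nmid a$, the
integer $v$ lies in one of at most $\gamma\ell$ residue classes modulo $\ell$. We
apply Lemma \ref{lem:sieve} to each class, with $\alpha=\ell$ and $Y=R/\ell$.
This is allowed, since $R/\ell^2\ge R^{1/5}\ge x^{3\theta}$. We obtain
\begin{equation}\label{eq:bad}
 \sum_{r\ \mathrm{bad}}w_a(r)
 \le\sum_{\substack{z<\ell\le R^{2/5}\\ \ell\ \mathrm{prime}}}
 \gamma\ell\cdot\frac{2R\,\Pi_a}{\ell^2}
 \le\frac{2\gamma}{\delta}R\,\Pi_a=\frac{\delta^2}{400}R\,\Pi_a,
\end{equation}
where we used $\sum_{z<p\le x}1/p=\log(1/\delta)+o(1)\le1/\delta$.

Suppose that $r\in\mathcal R$ is not bad. Then $r$ is squarefree, since
$\ell^2\mid r$ would give $K(ar/\ell;\ell)=0$. Also $P^-(r)>z>y$, and
\eqref{eq:product} gives
\[
 |K(a;r)|=\prod_{\ell\mid r}|K(ar/\ell;\ell)|\ge\eta_0^{1/\delta}.
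\]
By \eqref{eq:total} and \eqref{eq:bad}, these $r$ have total weight at least
$\delta^2R\,\Pi_a/400\gg x/(a\log x)$. This proves the proposition with
$\eta=\eta_0^{1/\delta}$.
\end{proof}

\section{Proof of the Theorems: the Upper Bound}\label{sec:upper}

We prove \eqref{eq:upper}. For positive integers $A,B$ we have
$\tau_A(c)\tau_B(c)\le\tau_{AB}(c)$. It is enough to check this for $c=p^\nu$.
The right-hand side then counts $A\times B$ matrices of non-negative integers
with sum $\nu$, and the left-hand side counts their possible row and column sums.
Hence, for an integer $s\ge0$ and $Z=N^s$,
\[
 \sum_{c\le x}\tau_N(c)^s\le\sum_{c\le x}\tau_Z(c)
 \le x(1+\log x)^{Z-1}\le xe^{2LZ}
\]
for large $x$. Given $k\ge L$, choose $s$ so that $k/(NL)<Z\le k/L$. Then
$s\le k$, and
\[
 \mathcal D(x,k)\le|h|^{s/2}N^{-ks}\sum_{c\le x}\tau_N(c)^s
 \le|h|^{k/2}Z^{-k}xe^{2k}\le x\Bigl(\frac{C_1L}{k}\Bigr)^k.
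\]
This is \eqref{eq:upper}. \qed

\section{Proof of the Theorems: the Lower Bound}\label{sec:lower}

We prove \eqref{eq:lower}. Put $\xi=\varepsilon/10$. By \eqref{eq:Ij}, we may fix
$j$ such that $(I_j/2)^{1/(2j)}\ge N^{1-\xi}$. Let $k$ satisfy \eqref{eq:range},
with $C_0\ge3/\xi$. The implied constants below depend on $\varepsilon$, but not
on $C_0$ or $k$. Put $\nu=\lceil(1+3\xi)k\rceil$. For large $x$,
\[
 \nu\le(1+4\xi)k,\qquad(1-\xi)\nu\ge(1+\xi)k,\qquad N^{\xi k}\ge(\log x)^2.
\]

Let $a$ be admissible with $\omega(a)=\nu$. In the sum of Proposition
\ref{prop:mixed}, the terms with $w_a(r)<(\log x)^{-2}$ contribute at most
$x/(a\log^2x)$, which is negligible. By \eqref{eq:wmax}, the number of remaining
terms is
\[
 \gg\frac{x}{a\log x}(2N^{2j})^{-\nu}\ge\frac xa\,e^{-O(k)}.
\]
For each remaining $r$, the integer $c=ar\le x$ is squarefree and coprime to $h$.
Moreover, by \eqref{eq:twist},
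\[
 |K(1;c)|=|K(a;r)|\bigl(M(a)w_a(r)\bigr)^{1/(2j)}
 \ge\frac{\eta N^{(1-\xi)\nu}}{\log x}\ge N^k.
\]
The integer $c$ determines $a$, which is the product of its prime factors up to
$y$. Therefore
\begin{equation}\label{eq:H}
 \mathcal N(x,k)\ge xe^{-O(k)}H,\qquad\text{where}\quad
 H=\sum_{\substack{a\ \mathrm{admissible}\\ \omega(a)=\nu}}\frac1a.
\end{equation}
We claim that
\begin{equation}\label{eq:Hbound}
 H\ge e^{-O(k)}(L/k)^{(1+5\xi)k}.
\end{equation}

Suppose first that $k\le(\log x)^{1/3}$. Then
$y^\nu\le\exp(2(\log x)^{5/6})\le x^{1-\xi}$, so every product of $\nu$ distinct
primes from $(\log x,y]$ is admissible. The reciprocals of these primes have sum
$(1/2+o(1))L$. Removing any $\nu$ of them lowers this sum by at most
$\nu/\log x\le1$. Choosing the primes one after another, we find that
\[
 H\ge\frac{(L/3)^\nu}{\nu!}\ge\Bigl(\frac{L}{6k}\Bigr)^\nu,
\]
and \eqref{eq:Hbound} follows.

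Suppose next that $k>(\log x)^{1/3}$. Let $a$ be the product of the first $\nu$
primes exceeding $p_0$. These primes are $O(\nu\log\nu)$, and hence are smaller
than $y$. In this range $\log\nu\sim\log(k/L)$ uniformly, so the prime number
theorem gives
\[
 \log a=(1+o(1))\nu\log\nu\le(1+5\xi)k\log(k/L)
\]
for large $x$. By \eqref{eq:range}, we have
$k\log(k/L)\le kL\le(1-10\xi)\log x$. Thus $a\le x^{1-\xi}$, and $a$ is
admissible. The bound $H\ge1/a$ now gives \eqref{eq:Hbound}.

Combining \eqref{eq:H} and \eqref{eq:Hbound}, we obtain
\[
 \mathcal N(x,k)\ge x\,C_2^{-k}(L/k)^{(1+\varepsilon/2)k},
\]
with a constant $C_2$ that does not depend on $C_0$. Finally, take $C_0$ so large
that $C_0^{\varepsilon/2}\ge C_2$. Then $C_2^{-k}\ge(L/k)^{\varepsilon k/2}$, and
\eqref{eq:lower} follows. This completes the proofs of Theorems \ref{thm:max},
\ref{thm:tail} and \ref{thm:hyper} and of Corollary \ref{cor:beta}. \qed

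\end{document}
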